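\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{thmy}{Theorem}
\renewcommand{\thethmy}{\Alph{thmy}}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\Wu}{W^u_{loc}}
\newcommand{\Ws}{W^s_{loc}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}

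\title[Coexistence without Fiber Bunching]{Coexistence of Measures with Simple Lyapunov Spectrum without Fiber Bunching}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that if a H\"older cocycle over a transitive subshift of finite type satisfies a twisting condition, then a gap in the Lyapunov spectrum of one periodic orbit forces the same gap for every fully supported ergodic measure with product structure. No bunching is assumed. For fiber-bunched cocycles, twisting follows from strong irreducibility on a single Grassmannian, and this answers a question of DeWitt and Mitsutani. In general irreducibility is not enough, and in dimension two we find the exact bunching constant at which it stops being enough. The method also shows that an open and dense set of H\"older cocycles, bunched or not, has simple spectrum, as conjectured by Viana.
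\end{abstract}

\maketitle

\section{Introduction}

The Lyapunov exponents of a linear cocycle vary with the invariant measure used to compute them, but in many situations their multiplicities do not. For independent products of matrices this goes back to Furstenberg \cite{Fu}, Guivarc'h and Raugi \cite{GR}, and Gol'dsheid and Margulis \cite{GM}: under an irreducibility hypothesis, the semigroup generated by the matrices decides whether two consecutive exponents differ.

DeWitt and Mitsutani \cite{DM} found a counterpart over subshifts of finite type. They assume that the cocycle is fiber bunched and strongly irreducible on both $\Gr(k,d)$ and $\Gr(d-k,d)$, and they consider ergodic, fully supported measures with continuous local product structure. Their theorem says that if $\lambda_k>\lambda_{k+1}$ for one such measure, then the same is true for all of them. They ask whether the first measure can be replaced by a single pinching orbit \cite[\S1.2]{DM}. The purpose of this paper is to answer that question and to remove fiber bunching.

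Throughout, $\Sigma$ is an infinite, transitive, two-sided subshift of finite type and $A\colon\Sigma\to\GL(d,\R)$ is $\alpha$-H\"older. We write $\cP$ for the class of ergodic, fully supported measures with product structure in the measurable sense of Definition \ref{def:product}. It contains the measures of \cite{DM}, and in particular all equilibrium states of H\"older potentials. A \emph{transition from $x$ to $y$} is a pair $(z,n)$ with $n\ge0$, $z\in\Wu(x)$ and $\sigma^nz\in\Ws(y)$. The following condition makes no reference to holonomies.

\begin{definition}\label{def:twisting}
Let $1\le k\le d-1$. The cocycle $A$ is \emph{$k$-twisting} if for all $x,y\in\Sigma$, every $\alpha$-H\"older map $\xi\colon\Wu(x)\to\Gr(k,d)$, and all finite collections of $\alpha$-H\"older maps $\zeta_1,\dots,\zeta_r\colon\Ws(y)\to\Gr(d-k,d)$, there is a transition $(z,n)$ from $x$ to $y$ with
\[
A^n(z)\xi(z)\cap\zeta_i(\sigma^nz)=0\qquad\text{for }i=1,\dots,r.
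\]
\end{definition}

\begin{thmy}\label{thm:main}
Let $A$ be a $k$-twisting H\"older cocycle. Suppose that $\lambda_k(\eta)>\lambda_{k+1}(\eta)$ for one ergodic measure $\eta$, which may be carried by a periodic orbit. Then $\lambda_k(\mu)>\lambda_{k+1}(\mu)$ for every $\mu\in\cP$.
\end{thmy}

To compare this with \cite{DM}, put
\[
K(A)=\lim_{n\to\infty}\ \sup_{x}\big(\|A^n(x)\|\,\|A^n(x)^{-1}\|\big)^{1/n},
\]
and call $A$ \emph{fiber bunched} if $K(A)<2^\alpha$. Let $s_1\ge\dots\ge s_d$ denote singular values.

\begin{thmy}\label{thm:bunched}
Let $A$ be fiber bunched and strongly irreducible on $\Gr(k,d)$. Then $A$ is $k$-twisting, and the following are equivalent:
\begin{enumerate}
\item $s_k(A^n(x))/s_{k+1}(A^n(x))$ is unbounded as $x\in\Sigma$ and $n\ge1$ vary;
\item $\lambda_k(\eta)>\lambda_{k+1}(\eta)$ for some ergodic measure $\eta$;
\item $\lambda_k(\mu)>\lambda_{k+1}(\mu)$ for every $\mu\in\cP$.
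\end{enumerate}
\end{thmy}

Thus a single pinching orbit suffices, even if it pinches at no definite rate. The hypothesis on $\Gr(d-k,d)$ and the continuity of the product structure are also unnecessary. Twisting is not confined to bunched cocycles: Proposition \ref{prop:onepoint} shows that it follows from a criterion of Bonatti--Viana type, with bunching required along just one periodic orbit.

One would like to drop fiber bunching from the theorem of \cite{DM} while keeping its irreducibility hypothesis unchanged. That statement is false, and in dimension two we can say exactly when.

\begin{thmy}\label{thm:threshold}
\leavevmode
\begin{enumerate}
\item Suppose that $K(A)<4^\alpha$ and that $A$ is strongly irreducible on $\Gr(1,d)$. Then either $A$ preserves a continuous conformal structure, or $\lambda_1(\mu)>\lambda_d(\mu)$ for every $\mu\in\cP$. In particular, for $d=2$ the theorem of \cite{DM} holds whenever $K(A)<4^\alpha$.
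\item Over the full shift on three symbols there is an $\alpha$-H\"older $\SL(2,\R)$-cocycle, strongly irreducible on $\Gr(1,2)$ and with $\|A(x)\|\|A(x)^{-1}\|\le4^\alpha$ for all $x$, such that one fully supported Bernoulli measure has simple spectrum and another does not.
\end{enumerate}
\end{thmy}

For a typical cocycle, neither bunching nor any other hypothesis is needed.

\begin{thmy}\label{thm:generic}
\leavevmode
\begin{enumerate}
\item There is a residual subset of $C^\alpha(\Sigma,\SL(d,\R))$ whose elements have simple spectrum for every $\mu\in\cP$. For each $\mu\in\cP$, the cocycles with simple spectrum contain an open and dense set.
\item Let $f$ be a $C^{1+\beta}$ diffeomorphism of a closed manifold $M$, and let $\mu$ be a non-atomic, ergodic, hyperbolic SRB measure. For every real $r>0$, an open and dense set of cocycles in $C^r(M,\SL(d,\R))$ has simple spectrum for $\mu$.
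\end{enumerate}
\end{thmy}

\subsection{Prior Results}
For fiber-bunched cocycles, Bonatti, G\'omez-Mont and Viana \cite{BGV} proved that generically $\lambda_1>\lambda_d$. Bonatti and Viana \cite{BV} and Avila and Viana \cite{AV1} gave criteria for simplicity in terms of a periodic point and a homoclinic point. Definition \ref{def:twisting} is modeled on the twisting condition for monoids of matrices in \cite{AV2}. Eskin and Matheus \cite{EM} showed that strongly irreducible cocycles over random walks are conformal on each Oseledets space, and Bader and Furman \cite{BF} derive simplicity from Zariski density by boundary theory.

Less is known without bunching. Viana \cite{Vi} proved that $\lambda_1>\lambda_d$ on an open and dense set of H\"older cocycles, and conjectured \cite[p.~648]{Vi} that the same holds for simplicity of the whole spectrum. Backes, Poletti and Varandas \cite{BPV} proved this among fiber-bunched cocycles over hyperbolic SRB measures, and asked for open sets of cocycles with simple spectrum that are neither bunched nor dominated. Theorem \ref{thm:generic} removes bunching from their open and dense statement. Butler \cite{Bu} showed that measurable invariant conformal structures are continuous without bunching. Theorem \ref{thm:threshold} shows that invariant line fields behave differently, even when the exponents vanish. Measurable conjugacies that are not continuous appear already in \cite{PW}.

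\subsection{Discussion}
A cocycle that is not bunched need not have holonomies, but each of its Oseledets spaces has them almost everywhere, because the distortion there is subexponential. This idea goes back to Ruelle's perturbation theorem \cite{Ru} and underlies the measurable connections used in measure rigidity; see \cite{BEFR}. We apply Ledrappier's invariance principle \cite{Le} to one Oseledets space with these holonomies. Product structure then turns an almost everywhere statement into an exact identity along \emph{every} transition from one typical point to itself (Proposition \ref{prop:core}). Theorems \ref{thm:main}, \ref{thm:threshold}(1) and \ref{thm:generic} each exploit that identity in a different way. For Theorem \ref{thm:generic} we follow the plan of \cite{Vi}: move the obstruction to a periodic point and destroy it by perturbing at homoclinic points.

Two matters are left open. For $d\ge3$ we do not know whether Theorem \ref{thm:bunched} persists in the range $2^\alpha\le K(A)<4^\alpha$. Also, Viana's conjecture covers all hyperbolic measures with local product structure and asserts that the exceptional set has infinite codimension. We prove openness and density only, and only for the measures in Theorem \ref{thm:generic}.

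\subsection{Structure of Paper}
Section \ref{sec:defs} fixes notation and lists the results we quote. Section \ref{sec:hol} constructs the holonomies and Section \ref{sec:core} applies the invariance principle to them. Sections \ref{sec:main}, \ref{sec:irred}, \ref{sec:threshold} and \ref{sec:generic} prove Theorems \ref{thm:main}, \ref{thm:bunched}, \ref{thm:threshold} and \ref{thm:generic}, respectively.

\section{Background and Definitions}\label{sec:defs}

Let $\sigma$ be the left shift on $\Sigma$, and let $\dist(x,y)=2^{-\min\{|n|\,:\,x_n\ne y_n\}}$. The sets $\Wu(x)$ and $\Ws(x)$ consist of the points that agree with $x$ at all coordinates $n\le0$ and $n\geq 0$, respectively. We put $\kappa=\alpha\log2$.

If $w=w_0\dots w_n$ is an admissible word with $w_0=x_0$ and $w_n=y_0$, then $xwy$ denotes the point $z\in\Wu(x)$ with $z_0\dots z_n=w$ and $\sigma^nz\in\Ws(y)$. For $n=0$ we write $[x,y]$. Transitions from $x$ to $y$ correspond in this way to words from $x_0$ to $y_0$. Words are concatenated by merging their common letter. If $p$ is periodic and $N$ is a multiple of its period, $p^{[N]}$ is the word $p_0\dots p_N$.

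As usual, $A^n(x)=A(\sigma^{n-1}x)\cdots A(x)$ and $A^{-n}(x)=A^n(\sigma^{-n}x)^{-1}$. For any $y,y'$ we have the identity
\begin{equation}\label{eq:telescope}
A^n(\sigma^{-n}y')A^{-n}(y)=\prod_{l=0}^{n-1}\big(I+A^l(\sigma^{-l}y)\Delta_lA^{-l}(y)\big),
\end{equation}
where $\Delta_l=A(\sigma^{-l-1}y')A(\sigma^{-l-1}y)^{-1}-I$ and the factor $l=0$ is on the left. If $A$ is fiber bunched, the holonomies
\[
H^s_{xy}=\lim_{n\to\infty}A^n(y)^{-1}A^n(x),\qquad H^u_{xy}=\lim_{n\to\infty}A^n(\sigma^{-n}y)A^{-n}(x)
\]
exist for $y\in\Ws(x)$ and $y\in\Wu(x)$, respectively. They are jointly continuous and satisfy $H_{yz}H_{xy}=H_{xz}$, $A(y)H_{xy}=H_{\sigma x\,\sigma y}A(x)$ and $\|H_{xy}-I\|\le C\dist(x,y)^\alpha$; see \cite{BGV,KS}.

The letter $\cA$ denotes an arbitrary $\alpha$-H\"older cocycle on a Euclidean space $V$, in practice an exterior power of $A$. Its \emph{adjoint} is the cocycle $x\mapsto\cA(\sigma^{-1}x)^T$ on $V^*$ over $\sigma^{-1}$.

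\subsection{Lyapunov Exponents}
For an ergodic measure $\mu$, let $\lambda_1(\mu)\ge\dots\ge\lambda_d(\mu)$ be the exponents of $A$ and let $L_j=\lambda_1+\dots+\lambda_j$. For a periodic point we write $\lambda_i(p)$. By Kalinin's theorem \cite[Thm.~1.4]{Ka}, the exponents of any ergodic measure can be approximated arbitrarily well by those of a periodic point.

Let $\lambda$ be the top exponent of $\cA$, let $F(x)$ be its Oseledets space, and let $G(x)$ be the sum of the other Oseledets spaces. We use the standard tempered estimates \cite{BP}. For every $\eps>0$ there is a measurable function $c\ge1$ with $c(\sigma^{\pm1}x)\le e^\eps c(x)$ such that, for $n\ge0$,
\begin{equation}\label{eq:tempered}
\|\cA^n(x)\|\le c(x)e^{n(\lambda+\eps)},\qquad\|\cA^{-n}(x)|_{F(x)}\|\le c(x)e^{-n(\lambda-\eps)}.
\end{equation}
If $F$ is a line, it grows exponentially faster than $G$ and makes a tempered angle with $G$, so we may also arrange that
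\begin{equation}\label{eq:temperedline}
\|\cA^n(x)\|\le c(x)\,\|\cA^n(x)|_{F(x)}\|.
\end{equation}
We fix an invariant set of full measure on which Oseledets' theorem and these estimates hold, for every $\eps$, for all exterior powers of $A$ and their adjoints. Its points are called \emph{regular}.

\subsection{Product Structure of Measures}
The cylinder $[i]=\{x_0=i\}$ is the product of a space of pasts and a space of futures. Let $\mu_i^-$ and $\mu_i^+$ be the marginals of $\mu|_{[i]}$.

\begin{definition}\label{def:product}
A measure $\mu$ has \emph{product structure} if $\mu_i^-\times\mu_i^+\ll\mu|_{[i]}$ for every symbol $i$.
\end{definition}

This property is used only through the next lemma.

\begin{lemma}\label{lem:typical}
Let $\mu\in\cP$ and let $X$ have full measure. Then there is $x\in X$ such that $z\in X$ for every transition $(z,n)$ from $x$ to itself.
\end{lemma}

\begin{proof}
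Fix a symbol $i$ and a word $w=w_0\dots w_n$ from $i$ to $i$. Let $\phi_w$ be the map on futures that prefixes $w$. Suppose $\mu_i^+(\phi_wB)=0$. By invariance of $\mu$, the set $\{\text{pasts ending in }w\}\times B$ is null for $\mu$, hence for $\mu_i^-\times\mu_i^+$. Its first factor has positive measure because $\mu$ has full support, so $\mu_i^+(B)=0$. Thus $x\mapsto xwx$ is nonsingular for $\mu_i^-\times\mu_i^+$. Since $X$ has full measure for this product and there are countably many words, almost every $x$ for the product will do.
\end{proof}

\subsection{Grassmannians and Arrangements}
We embed $\Gr(k,d)$ in $\PP\Lambda^k\R^d$ by Pl\"ucker vectors. A matrix $g$ acts on $\Gr(k,d)$ with Lipschitz constant at most $\|g\|\|g^{-1}\|$. We say that two subspaces \emph{meet} if their intersection is nonzero.

Following \cite{DM}, $A$ is \emph{strongly reducible on $\Gr(k,d)$} if there are finitely many continuous maps $S_i$ from $\Sigma$ to subspaces of $\Lambda^k\R^d$, each of constant dimension, such that the sets $\cL(x)=\bigcup_i\PP S_i(x)\cap\Gr(k,d)$ are nonempty, proper, and satisfy $A(x)\cL(x)=\cL(\sigma x)$. Otherwise $A$ is \emph{strongly irreducible on $\Gr(k,d)$}.

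\subsection{Invariant Measures on Projective Space}
We need two classical results.

\begin{theorem}[Ledrappier {\cite[Thm.~1]{Le}}; see also \cite{AV3}]\label{thm:ledrappier}
Let $f$ be an invertible measure preserving map of a Lebesgue probability space. Let $\mathcal B$ be a $\sigma$-algebra such that $f^{-1}\mathcal B\subseteq\mathcal B$ and the $f^n\mathcal B$ generate. Let $B$ be a $\mathcal B$-measurable $\GL(m,\R)$-cocycle over $f$, with $\log\|B^{\pm1}\|$ integrable and all exponents equal. Then every measurable family of probability measures $\nu_x$ on $\PP\R^m$ with $B(x)\nu_x=\nu_{fx}$ is $\mathcal B$-measurable mod $0$.
\end{theorem}

\begin{lemma}[Furstenberg]\label{lem:furstenberg}
Let $H\subseteq\GL(E)$ be the stabilizer of a probability measure $\nu$ on $\PP E$. Either $H$ has compact image in $\PGL(E)$, and so preserves a conformal structure, or $H$ permutes a finite nonempty family of proper nonzero subspaces of equal dimension.
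\end{lemma}

\begin{proof}
In the noncompact case $\nu$ is carried by two proper subspaces \cite[Lem.~3.2.1]{Zi}. Among the subspaces of positive measure, keep those of least dimension, and among these keep the finitely many of greatest measure.
\end{proof}

\section{Holonomies of Oseledets Subspaces}\label{sec:hol}

The estimates in this section all come from one inequality.

\begin{lemma}\label{lem:product}
Let $A_i,B_i$, $0\le i<n$, belong to a unital normed algebra, and suppose that $\|A_{j-1}\cdots A_i\|\le c_i$ for $0\le i\le j\le n$. Then
\[
\|B_{n-1}\cdots B_0-A_{n-1}\cdots A_0\|\le c_0\Big(\exp\Big(\sum_{i=0}^{n-1}c_{i+1}\|B_i-A_i\|\Big)-1\Big).
\]
\end{lemma}

\begin{proof}
Write $B_i=A_i+(B_i-A_i)$ and expand. The term in which the differences occupy a set $J$ of positions has norm at most $c_0\prod_{i\in J}c_{i+1}\|B_i-A_i\|$. Sum over nonempty $J$.
\end{proof}

\subsection{Leading Subspaces}
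We call $F\subseteq V$ a \emph{leading subspace} for $\cA$ at $x$ if there are numbers $\lambda^-\le\lambda^+<\lambda^-+\kappa$ such that, for every $\eps>0$, there is $C$ with
\[
\|\cA^{n-j}(\sigma^{-n}x)\|\le Ce^{\eps n}e^{(n-j)\lambda^+},\qquad\|\cA^{-n}(x)|_F\|\le Ce^{\eps n}e^{-n\lambda^-}\qquad(0\le j\le n).
\]
By \eqref{eq:tempered}, the top Oseledets space at a regular point is leading, with $\lambda^\pm=\lambda$. At a periodic point, an invariant subspace of the return map is leading if all of its exponents are less than $\kappa$ below the top exponent.

\begin{lemma}\label{lem:holonomy}
Let $F$ be leading at $x$. The limit
\[
U_x(z)=\lim_{n\to\infty}\cA^n(\sigma^{-n}z)\cA^{-n}(x)|_F
\]
exists in the $\alpha$-H\"older norm of functions of $z\in\Wu(x)$, and each $U_x(z)\colon F\to V$ is injective. For $v\in F$, the vector $v'=U_x(z)v$ is the only one satisfying
\begin{equation}\label{eq:shadow}
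\limsup_{n\to\infty}\tfrac1n\log\|\cA^{-n}(z)v'-\cA^{-n}(x)v\|<-\lambda^+.
\end{equation}
\end{lemma}

\begin{proof}
Work in the Banach algebra of bounded $\alpha$-H\"older maps $\Wu(x)\to\operatorname{End}V$. In this algebra $\cA\circ\sigma^{-i}$ is within $Ce^{-\kappa i}$ of the constant $\cA(\sigma^{-i}x)$. Divide the factors by $e^{\lambda^+}$ and apply Lemma \ref{lem:product}, with weight $Ce^{\eps i}$ at time $-i$ and $\eps<\kappa$. This gives
\begin{equation}\label{eq:leafbound}
\|\cA^{n-j}\circ\sigma^{-n}\|_{C^\alpha}\le C'e^{\eps n}e^{(n-j)\lambda^+}.
\end{equation}
Put $U_{j,n}(z)=\cA^{n-j}(\sigma^{-n}z)\cA^{-n}(x)|_F$. Then
\[
U_{j,n+1}(z)-U_{j,n}(z)=\cA^{n-j}(\sigma^{-n}z)\big(\cA(\sigma^{-n-1}z)-\cA(\sigma^{-n-1}x)\big)\cA^{-n-1}(x)|_F,
\]
which has H\"older norm $O\big(e^{-j\lambda^+}e^{n(2\eps+\lambda^+-\lambda^--\kappa)}\big)$. For small $\eps$ this is summable in $n$. The case $j=0$ gives the limit. For general $j$, summing over $n\ge j$ gives
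\[
\|\cA^{-j}(z)U_x(z)-\cA^{-j}(x)|_F\|=O\big(e^{j(2\eps-\lambda^--\kappa)}\big),
\]
and \eqref{eq:shadow} follows. By \eqref{eq:leafbound}, every $u\ne0$ has $\liminf\frac1n\log\|\cA^{-n}(z)u\|\ge-\lambda^+$. This proves uniqueness. The same inequality at $x$ shows that $v'=0$ forces $v=0$.
\end{proof}

In both of our examples we take $F=F(x)$ with an invariant complement $G(x)$ carrying smaller exponents. Let $\pi_x$ be the projection onto $F(x)$ along $G(x)$. The annihilator of $G(x)$ is leading for the adjoint cocycle. Applying Lemma \ref{lem:holonomy} to the adjoint and transposing, we obtain surjective maps
\[
S_x(z)=\lim_{n\to\infty}\pi_x\cA^n(x)^{-1}\cA^n(z)\colon V\to F(x),
\]
which are $\alpha$-H\"older in $z\in\Ws(x)$. Directly from the limits,
\[
U_{\sigma x}(\sigma z)\cA(x)=\cA(z)U_x(z),\qquad S_{\sigma x}(\sigma z)\cA(z)=\cA(x)S_x(z)
\]
wherever both sides are defined. To a transition $\tau=(z,n)$ from $x$ to $y$ we attach the operator
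\[
T_\tau=S_y(\sigma^nz)\,\cA^n(z)\,U_x(z)\colon F(x)\to F(y).
\]

The next lemma describes a long stay near a periodic orbit.

\begin{lemma}\label{lem:passage}
Let $p$ be periodic and let $V=F\oplus G$ be invariant under the return map. Suppose that the exponents on $F$ lie in $[\lambda^-,\lambda^+]$ and those on $G$ are at most $\lambda^+-\gamma$, where $2(\lambda^+-\lambda^-)<\gamma\le\kappa$. Write $P^N=\cA^N(p)|_F$ for multiples $N$ of the period. Then for every $\eps>0$, uniformly in $z\in\Ws(p)$ and $z'\in\Wu(p)$,
\begin{align}
\cA^N(\sigma^{-N}z')&=U_p(z')P^N\pi_p+O(e^{N(\lambda^+-\gamma+\eps)}),\label{eq:out}\\
\cA^N(z)&=P^NS_p(z)+O(e^{N(\lambda^+-\gamma+\eps)}).\label{eq:in}
\end{align}
For even multiples $N$ of the period,
\begin{equation}\label{eq:through}
\cA^N(zp^{[N]}z')=U_p(z')P^NS_p(z)+o\big(\|(P^N)^{-1}\|^{-1}\big).
\end{equation}
\end{lemma}

\begin{proof}
Rescale so that $\lambda^+=0$. By Lemma \ref{lem:product} with constant weights, every product of $j$ consecutive factors along the forward orbit of $z$ or the backward orbit of $z'$ has norm $O(e^{\eps j})$.

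On $F$, estimate \eqref{eq:out} follows from $\cA^N(\sigma^{-N}z')U_p(\sigma^{-N}z')=U_p(z')P^N$, because $U_p(\sigma^{-N}z')$ is within $O(e^{-\kappa N})$ of the inclusion. On $G$ we use
\[
\cA^N(\sigma^{-N}z')=\cA^N(p)+\sum_{j=0}^{N-1}\cA^j(\sigma^{-j}z')\big(\cA(\sigma^{-j-1}z')-\cA(\sigma^{-j-1}p)\big)\cA^{N-j-1}(p).
\]
The restriction of each term to $G$ is $O(e^{N(\eps-\gamma)})$, since $\gamma\le\kappa$. As $\eps$ is arbitrary, this proves \eqref{eq:out}. Estimate \eqref{eq:in} is the same statement for the adjoint.

Let $N=2M$ and $y=zp^{[N]}z'$. The first $M$ iterates of $y$ are $2^{-M}$-close to those of $z$, and the next $M$ are $2^{-M}$-close to those of $\sigma^{-M}z'$. By Lemma \ref{lem:product},
\[
\cA^N(y)=\cA^M(\sigma^{-M}z')\cA^M(z)+O(Me^{-\kappa M+\eps N}).
\]
Inserting \eqref{eq:out} and \eqref{eq:in} gives \eqref{eq:through} with error $O(e^{N(2\eps-\gamma/2)})$. This is small enough because $-\gamma/2<\lambda^-$.
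\end{proof}

\subsection{Blocks}
We now specialize to exterior powers. A \emph{block of type $(a,e)$} at $x$ is a splitting $\R^d=E^+\oplus E\oplus E^-$, with $\dim E^+=a$ and $\dim E=e$, of one of two kinds.

In the first kind, $x$ is regular, $E$ is an Oseledets space, and $E^\pm$ are the sums of the faster and slower Oseledets spaces. In the second kind, $x$ is periodic and its exponents satisfy
\begin{equation}\label{eq:thin}
2d\,(\lambda_{a+1}-\lambda_{a+e})<\gamma:=\min\{\kappa,\ \lambda_a-\lambda_{a+1},\ \lambda_{a+e}-\lambda_{a+e+1}\},
\end{equation}
where terms involving $\lambda_0$ or $\lambda_{d+1}$ are omitted. Then $E^+$, $E$, $E^-$ are the invariant subspaces carrying the first $a$, the next $e$, and the remaining exponents. We call a block of the second kind \emph{thin}.

For $0\le j\le e$, consider the subspace $\Lambda^aE^+\wedge\Lambda^jE$ and the cocycle $\Lambda^{a+j}A$. For the first kind this subspace is the top Oseledets space, and for the second it satisfies the hypotheses of Lemma \ref{lem:passage}. Write $U^j_x$, $S^j_x$, $T^j_\tau$ for the resulting maps. We identify $\Lambda^aE^+\wedge E$ with $E$, which is canonical up to a scalar. From now on $T_\tau$ means $T^1_\tau\colon E(x)\to E(y)$.

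For a subspace $W\subseteq E$ define
\begin{align*}
\xi_W(z)&=\lim_{n\to\infty}A^n(\sigma^{-n}z)A^{-n}(x)(E^+\oplus W),&&z\in\Wu(x),\\
\zeta_W(z)&=\lim_{n\to\infty}A^n(z)^{-1}A^n(x)(W\oplus E^-),&&z\in\Ws(x).
\end{align*}
The first limit exists, and its Pl\"ucker vector is the image of that of $E^+\oplus W$ under the injective map $U^{\dim W}_x(z)$. The annihilator of the second is obtained in the same way from the adjoint. Hence these plane fields are $\alpha$-H\"older in $z$, jointly continuous in $(W,z)$, and increasing in $W$.

\begin{lemma}\label{lem:schur}
Let $\tau=(z,n)$ be a transition between blocks of type $(a,e)$ at $x$ and $y$, and suppose that $T^0_\tau\ne0$. For all subspaces $W\subseteq E(x)$ and $W'\subseteq E(y)$,
\[
\dim\big(A^n(z)\xi_W(z)\cap\zeta_{W'}(\sigma^nz)\big)=\dim\big(W\cap T_\tau^{-1}(W')\big).
\]
In particular, $T_\tau$ is invertible if and only if $T^e_\tau\ne0$.
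\end{lemma}

\begin{proof}
Put $X_W=A^n(z)\xi_W(z)$ and $Y_{W'}=\zeta_{W'}(\sigma^nz)$. The hypothesis says that $\R^d=X_0\oplus Y_E$. Let $\omega$ and $\omega^*$ be Pl\"ucker vectors of $X_0$ and of the annihilator of $Y_E$. For $u\in E(x)$ we have $X_{\R u}\supseteq X_0$, so
\[
\Lambda^{a+1}A^n(z)\,U^1_x(z)u=\omega\wedge\phi(u)
\]
for a unique $\phi(u)\in Y_E$. The map $\phi$ is linear and injective. By monotonicity and a dimension count, $X_W=X_0\oplus\phi(W)$ for every $W$.

Dually, for $u^*\in E(y)^*$ we have $u^*\circ S^1_y(\sigma^nz)=\omega^*\wedge\psi(u^*)$ with $\psi(u^*)$ vanishing on $X_0$. The space $Y_{W'}$ is cut out in $Y_E$ by the forms $\psi(u^*)$ with $u^*|_{W'}=0$. Now
\[
u^*(T_\tau u)=\omega^*(\omega)\cdot\psi(u^*)(\phi(u)),\qquad\omega^*(\omega)\ne0,
\]
so $X_W\cap Y_{W'}=\phi(W\cap T_\tau^{-1}(W'))$. For the last assertion take $W=E(x)$ and $W'=0$.
\end{proof}

\section{An Invariant Measure for All Transitions}\label{sec:core}

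\begin{proposition}\label{prop:core}
Let $\mu\in\cP$ and let $E$ be an Oseledets space of $A$. Every set of full measure contains a regular point $x$ for which there is a probability measure $\nu$ on $\PP E(x)$ with the following property. For every transition $\tau$ from $x$ to itself, all the maps $T^j_\tau$ are invertible and $T_\tau\nu=\nu$.
\end{proposition}

\begin{proof}
Let $\cA$ be an exterior power of $A$, with top exponent $\lambda$ and top Oseledets space $F$. Suppose that $x$ and $z\in\Wu(x)$ are both regular. By \eqref{eq:shadow}, the vectors in the image of $U_x(z)$ have backward exponent $-\lambda$. Hence $U_x(z)$ is an isomorphism $F(x)\to F(z)$. By the uniqueness in Lemma \ref{lem:holonomy}, $U_z(\cdot)U_x(z)=U_x(\cdot)$. Therefore the space of functions on $\Wu(x)$
\[
\cF(x)=\{U_x(\cdot)v:v\in F(x)\}
\]
depends only on the past of the regular point $x$. Evaluation at $x$ identifies $\cF(x)$ with $F(x)$, and conjugates $\cA|_F$ to the cocycle
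\[
B(x)\colon\cF(x)\to\cF(\sigma x),\qquad(B(x)s)(z)=\cA(\sigma^{-1}z)\,s(\sigma^{-1}z).
\]
Give $\cF(x)$ the supremum norm. Using John's ellipsoid, choose a basis that depends measurably on $\cF(x)$ alone and in which this norm is within a factor $\sqrt m$ of the Euclidean norm, where $m=\dim F$. In these bases $B$ is bounded, and $B(\sigma^{-1}x)$ is a measurable function of the past of $x$.

We check the other hypotheses of Theorem \ref{thm:ledrappier}. The function $\log|\det B|$ is bounded above and measurably cohomologous to a bounded function. Its Birkhoff averages thus converge in measure to a finite limit, so it is integrable. Since $\|B^{-1}\|\le\|B\|^{m-1}/|\det B|$, both $\log\|B^{\pm1}\|$ are integrable. The measurable conjugacy with $\cA|_F$ shows that $\frac1n\log(\|B^n\|\|(B^n)^{-1}\|)\to0$ in measure. So all exponents of $B$ are equal.

Choose a measurable family $\nu_x$ of probability measures on $\PP F(x)$ with $\cA(x)\nu_x=\nu_{\sigma x}$. One exists by the Markov--Kakutani theorem. Apply Theorem \ref{thm:ledrappier} to $B(\sigma^{-1}x)^{-1}$ over $\sigma^{-1}$. It shows that $\nu_x$, regarded as a measure on $\PP\cF(x)$, is almost surely a function of the past. In other words,
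\[
U_x(z)\nu_x=\nu_z
\]
whenever $z\in\Wu(x)$ and both points belong to a certain set of full measure.

Carry out the same construction for the adjoint, and transpose the resulting cocycle. We get a cocycle over $\sigma$ that depends only on the future, is log-integrable together with its inverse, and is measurably conjugate to $\cA|_F$. Thus $S_x(z)$ restricts to an isomorphism $F(z)\to F(x)$ for regular $x$ and $z\in\Ws(x)$. By Theorem \ref{thm:ledrappier},
\[
S_x(z)\nu_z=\nu_x
\]
when both points belong to a set of full measure.

Let $X$ be an invariant set of full measure, contained in the given one, on which all these relations hold for all exterior powers. Take $x$ from Lemma \ref{lem:typical}. If $\tau=(z,n)$ is a transition from $x$ to itself, then $z$ and $\sigma^nz$ lie in $X$. So $S_x(\sigma^nz)\cA^n(z)U_x(z)$ is a composition of isomorphisms
\[
F(x)\to F(z)\to F(\sigma^nz)\to F(x)
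\]
taking $\nu_x$ to $\nu_z$, then to $\nu_{\sigma^nz}$, then back to $\nu_x$. Take $\cA=\Lambda^{a+j}A$ for invertibility, and $\cA=\Lambda^{a+1}A$ for the measure $\nu$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

We first isolate the form of pinching that the proof uses.

\begin{definition}\label{def:pinching}
The cocycle $A$ is \emph{$k$-pinching} if there are points $q,q'$, words $w^i=w^i_0\dots w^i_{N_i}$ from $q_0$ to $q'_0$, and $\alpha$-H\"older maps
\[
\zeta_*\colon\Ws(q)\to\Gr(d-k,d),\qquad\xi_*\colon\Wu(q')\to\Gr(k,d)
\]
with the following property. For all $z\in\Ws(q)$ and $z'\in\Wu(q')$, the points $y_i=zw^iz'$ satisfy $y_i\to z$ and $\sigma^{N_i}y_i\to z'$. Moreover, suitable scalar multiples of $\Lambda^kA^{N_i}(y_i)$ converge to a rank one operator whose image is $\xi_*(z')$ and which kills exactly those $k$-planes that meet $\zeta_*(z)$.
\end{definition}

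\begin{lemma}\label{lem:pinching}
The cocycle $A$ is $k$-pinching in each of the following cases:
\begin{enumerate}
\item[(a)] $\lambda_k(\eta)>\lambda_{k+1}(\eta)$ for some ergodic measure $\eta$;
\item[(b)] $A$ is fiber bunched and $s_k(A^n(x))/s_{k+1}(A^n(x))$ is unbounded.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) By Kalinin's theorem, some periodic point $p$ has $\lambda_k(p)>\lambda_{k+1}(p)$. Apply \eqref{eq:through} to $\Lambda^kA$, with $F$ the top eigenline of the return map. Take $q=q'=p$ and the words $p^{[N]}$. The vector $U_p(z')$ and the covector $S_p(z)$ are nonzero limits of decomposable ones, so they define $\xi_*(z')$ and $\zeta_*(z)$.

(b) Choose $x^i$ and $N_i$ along which the ratio tends to infinity. Necessarily $N_i\to\infty$. After passing to a subsequence, $x^i\to q$ and $\sigma^{N_i}x^i\to q'$. By the singular value decomposition we may also assume that the normalized maps $\Lambda^kA^{N_i}(x^i)$ converge to a rank one operator determined by a $k$-plane $\xi$ and a $(d-k)$-plane $\zeta$. Let $w^i=x^i_0\dots x^i_{N_i}$. Omitting the index $i$ and putting $u=[z,x]$, we have
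\[
A^N(y)=H^u_{\sigma^Nu\,\sigma^Ny}\,H^s_{\sigma^Nx\,\sigma^Nu}\,A^N(x)\,H^s_{ux}\,H^u_{yu}.
\]
The four holonomies converge to $H^u_{q'z'}$, $I$, $H^s_{zq}$ and $I$. So we may take $\xi_*(z')=H^u_{q'z'}\xi$ and $\zeta_*(z)=H^s_{qz}\zeta$.
\end{proof}

Theorem \ref{thm:main} follows from Lemma \ref{lem:pinching}(a) and the next proposition.

\begin{proposition}\label{prop:gap}
If $A$ is $k$-twisting and $k$-pinching, then $\lambda_k(\mu)>\lambda_{k+1}(\mu)$ for every $\mu\in\cP$.
\end{proposition}

\begin{proof}
Suppose that $\lambda_k(\mu)=\lambda_{k+1}(\mu)$, and let $(a,e)$ be the type of the corresponding Oseledets block. Then $j=k-a$ satisfies $1\le j\le e-1$. Take $x$ and $\nu$ from Proposition \ref{prop:core}, write $E=E(x)$, and let $H\subseteq\GL(E)$ be the stabilizer of $\nu$. For every transition $\tau=(z,n)$ from $x$ to itself we have $T_\tau\in H$, and Lemma \ref{lem:schur} gives
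\begin{equation}\label{eq:meet}
A^n(z)\xi_W(z)\text{ meets }\zeta_{W'}(\sigma^nz)\iff T_\tau W\text{ meets }W'.
\end{equation}
We use this with $\dim W=j$ and $\dim W'=e-j$, so that $\xi_W$ and $\zeta_{W'}$ have dimensions $k$ and $d-k$. Lemma \ref{lem:furstenberg} leaves two cases.

\smallskip
\textbf{Case 1:} \emph{$H$ permutes subspaces $W_1,\dots,W_r$ of dimension $s$, with $0<s<e$.}
Choose a $j$-plane $W$ that contains or is contained in $W_1$. For each $i$ choose an $(e-j)$-plane $W'_i$ that contains or is contained in $W_i$. If $T_\tau W_1=W_i$, then $T_\tau W$ and $W_i'$ intersect $W_i$ in subspaces of dimensions $\min(j,s)$ and $\min(e-j,s)$. These two numbers add up to more than $s$, so $T_\tau W$ meets $W'_i$. By \eqref{eq:meet}, the fields $\xi_W$ and $\zeta_{W'_1},\dots,\zeta_{W'_r}$ contradict twisting.

\smallskip
\textbf{Case 2:} \emph{$H$ has compact image in $\PGL(E)$.}
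Take $q,q',w^i,\zeta_*,\xi_*$ from Definition \ref{def:pinching}. By twisting, there are a transition $(u,m)$ from $x$ to $q$ and a transition $(u',m')$ from $q'$ to $x$ for which the sets
\begin{align*}
\mathcal V&=\{W:\dim W=j,\ A^m(u)\xi_W(u)\cap\zeta_*(\sigma^mu)=0\},\\
\mathcal V'&=\{W':\dim W'=e-j,\ A^{m'}(u')\xi_*(u')\cap\zeta_{W'}(\sigma^{m'}u')=0\}
\end{align*}
are nonempty. Each is the complement of a hyperplane section in a Grassmannian of $E$.

Let $\tau_i=(z_i,n_i)$ be the transition from $x$ to itself whose word consists of the word of $(u,m)$, then $w^i$, then the word of $(u',m')$. Passing to a subsequence, $T_{\tau_i}\to T$ in $\PGL(E)$. Fix a $j$-plane $W_0$ and an $(e-j)$-plane $W_0'$ that meet. The conditions $T^{-1}hW_0\in\mathcal V$ and $hW'_0\in\mathcal V'$ define nonempty Zariski open sets of $h\in\GL(E)$, so some $h$ satisfies both. Thus there are $W\in\mathcal V$ and $W'\in\mathcal V'$ such that $TW$ meets $W'$.

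Put $W^i=T_{\tau_i}^{-1}TW$, so that $W^i\to W$. Since $z_i\to u$, the planes $A^m(z_i)\xi_{W^i}(z_i)$ converge to a plane that does not meet $\zeta_*(\sigma^mu)$. Pinching then gives
\[
A^{n_i}(z_i)\xi_{W^i}(z_i)\longrightarrow A^{m'}(u')\xi_*(u').
\]
This limit does not meet $\zeta_{W'}(\sigma^{m'}u')=\lim\zeta_{W'}(\sigma^{n_i}z_i)$. By \eqref{eq:meet}, for large $i$ the plane $T_{\tau_i}W^i=TW$ does not meet $W'$. This is a contradiction.
\end{proof}

\section{Strong Irreducibility and Twisting}\label{sec:irred}

The following proof adapts the extremal argument of \cite{AV1} and \cite[Prop.~3.3]{DM}, counting subspaces where those papers measure them. Bochi and Garibaldi \cite{BG} prove a related statement for a single vector.

\begin{proposition}\label{prop:irred}
If $A$ is fiber bunched and strongly irreducible on $\Gr(k,d)$, then $A$ is $k$-twisting.
\end{proposition}

\begin{proof}
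Suppose that $\xi$ on $\Wu(x)$ and $\zeta_1,\dots,\zeta_r$ on $\Ws(q)$ violate Definition \ref{def:twisting}. For $y\in\Sigma$ and a word $w=w_0\dots w_n$ from $x_0$ to $y_0$, put
\[
\xi^w(y)=H^s_{\sigma^nz\;y}\,A^n(z)\,\xi(z),\qquad z=xwy.
\]
This plane is continuous in $y\in[w_n]$. Let $\cL(y)$ be the smallest finite union of subspaces of $\Lambda^k\R^d$ that contains the Pl\"ucker vectors of all the $\xi^w(y)$. It exists because such unions are closed under intersection and satisfy the descending chain condition. By the properties of holonomies,
\begin{equation}\label{eq:Lmono}
A(y)\cL(y)\subseteq\cL(\sigma y),\qquad H^s_{yy'}\cL(y)=\cL(y')\quad\text{for }y'\in\Ws(y).
\end{equation}

\smallskip
\textbf{Step 1:} \emph{$\cL(q^*)\neq\Lambda^k\R^d$ for some point $q^*$.}
Put $q^N=\sigma^{-N}q$ and $\zeta_i^N=A^{-N}(q)\zeta_i(q)$. Along a subsequence, $q^N\to q^*$ and $\zeta^N_i\to\zeta_i^*$. Fix a word $w=w_0\dots w_n$ from $x_0$ to $q^*_0$, and put $z=xwq^N$ and $u=\sigma^{n+N}z$. Then $(z,n+N)$ is a transition from $x$ to $q$, so $A^{n+N}(z)\xi(z)$ meets some $\zeta_i(u)$. Equivalently, $\xi^w(q^N)$ meets $A^{-N}(q)H^s_{uq}\zeta_i(u)$.

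Now $H^s_{uq}\zeta_i(u)$ is within $O(2^{-\alpha N})$ of $\zeta_i(q)$, and the Lipschitz constant of $A^{-N}(q)$ on the Grassmannian is $o(2^{\alpha N})$. In the limit, $\xi^w(q^*)$ meets some $\zeta_i^*$. So $\cL(q^*)$ lies in a union of $r$ hyperplanes.

\smallskip
\textbf{Step 2:} \emph{$\cL$ is continuous and invariant.}
The \emph{components} of a finite union of subspaces are its maximal subspaces. Its \emph{profile} lists the number of components of each dimension, starting with the largest dimension. Order profiles lexicographically; this is a well-ordering. If $\cL\subseteq\cL'$, every component of $\cL$ lies in a component of $\cL'$. Descending induction on the dimension shows that the profile of $\cL$ is at most that of $\cL'$, with equality only if $\cL=\cL'$.

Let $t$ be the least profile of any $\cL(y)$, attained at $y^*$. By \eqref{eq:Lmono}, the profile equals $t$ on the dense set $\bigcup_{n\geq0}\sigma^{-n}\Ws(y^*)$. Suppose that $y^n\to y$ and that each $\cL(y^n)$ has profile $t$. Along a subsequence the components converge. The union of their limits contains every $\xi^w(y)$ and has profile at most $t$. By minimality of $t$, this union is $\cL(y)$, it has profile $t$, and the limits are exactly its components.

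Hence the profile is constant, the components vary continuously, and the inclusion in \eqref{eq:Lmono} is an equality. Since $\Sigma$ is totally disconnected, the components can be labeled continuously. They are proper by Step 1, and finitely many hyperplane sections cannot cover $\Gr(k,d)$. So $A$ is strongly reducible on $\Gr(k,d)$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:bunched}]
Twisting is Proposition \ref{prop:irred}. The implications $(3)\Rightarrow(2)\Rightarrow(1)$ are clear. For $(1)\Rightarrow(3)$, combine Lemma \ref{lem:pinching}(b) with Proposition \ref{prop:gap}.
\end{proof}

Next we verify twisting without global bunching. If $p$ is periodic and $\lambda_1(p)-\lambda_d(p)<\kappa$, then all of $\R^d$ is leading for $A$ at $p$. In this case $U_p$, $S_p$ and $T_\tau$ are invertible $d\times d$ matrices.

\begin{proposition}\label{prop:onepoint}
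Let $p$ be periodic with $\lambda_1(p)>\dots>\lambda_d(p)>\lambda_1(p)-\kappa$. Suppose that for some transition $\tau$ from $p$ to itself, every minor of $T_\tau$ in an eigenbasis of the return map is nonzero. Then $A$ is $k$-twisting for every $k$, and every $\mu\in\cP$ has simple spectrum.
\end{proposition}

\begin{proof}
Let $\xi$ and $\zeta_1,\dots,\zeta_r$ be as in Definition \ref{def:twisting}. Push $\xi$ forward along a transition from $x$ to $p$, and pull the $\zeta_i$ back along a transition from $p$ to $y$. We may then assume that $x\in\Ws(p)$ and $y\in\Wu(p)$. Let $\tau=(b,n)$ have word $w$, and put $z_N=xp^{[N]}wp^{[N]}y$.

The maps $S$ conjugate the cocycle along the forward orbit of $x$ to the cocycle along the orbit of $p$, with bounded conjugacies. So products of $l$ factors along that forward orbit have distortion $O(K^l)$ for some $K<2^\alpha$. Apply \eqref{eq:telescope} to $\sigma^Nx$ and $\sigma^Nz_N$. Here $\Delta_l=O(2^{-\alpha l})$, so dominated convergence gives
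\[
A^N(z_N)A^N(x)^{-1}\longrightarrow U_p(b).
\]
Since $\dist(\xi(z_N),\xi(x))=O(2^{-\alpha N})$, the plane $A^N(x)\xi(z_N)$ is asymptotic to
\[
A^N(x)\xi(x)=S_p(\sigma^Nx)^{-1}A^N(p)S_p(x)\xi(x).
\]
This converges to a coordinate plane $\Xi$ of the eigenbasis, because the eigenvalues have distinct moduli. Thus $A^N(z_N)\xi(z_N)\to U_p(b)\Xi$.

Symmetrically, the pullback of $\zeta_i$ from time $2N+n$ to time $N+n$ converges to $S_p(\sigma^nb)^{-1}Z_i$ for a coordinate plane $Z_i$. By hypothesis $T_\tau\Xi\cap Z_i=0$ for all $i$. So the transition $(z_N,2N+n)$ works for large $N$. The last assertion follows from Theorem \ref{thm:main}.
\end{proof}

\begin{remark}
The hypotheses of Proposition \ref{prop:onepoint} are open, and they involve $A$ only on the orbits of $p$ and $b$. At other periodic orbits we may prescribe large distortion, and non-real eigenvalues in each pair of consecutive positions. This gives open sets of twisting cocycles with simple spectrum that are not fiber bunched and have no dominated splitting, as requested in \cite{BPV}.
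\end{remark}

\section{Furstenberg's Theorem and the Optimal Bunching Constant}\label{sec:threshold}

\begin{proof}[Proof of Theorem \ref{thm:threshold}(1)]
Suppose that $\lambda_1(\mu)=\lambda_d(\mu)$ for some $\mu\in\cP$. Apply Proposition \ref{prop:core} with $E=\R^d$. We obtain a point $x$, H\"older maps $U=U_x$ and $S=S_x$ with values in $\GL(d,\R)$, and a measure $\nu$ whose stabilizer $H$ contains every $T_\tau$. We will construct a continuous map $\Phi\colon\Sigma\to\GL(d,\R)/H$ with $\Phi(\sigma y)=A(y)\Phi(y)$.

For each symbol $i$, fix a word from $x_0$ to $i$ and a word from $i$ to $x_0$. Given $y\in\Sigma$ and $n,m\ge0$, let $y^{n,m}$ be the point that agrees with $y$ on $[-n,m]$ and is continued on both sides by these words, and then by the past and the future of $x$. Then $\sigma^{-n'}y^{n,m}\in\Wu(x)$ and $\sigma^{m'}y^{n,m}\in\Ws(x)$, where $n'-n$ and $m'-m$ are the lengths of the added words. Since the operator of this transition lies in $H$, we may define a coset in two ways:
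\[
\Phi_{n,m}(y)=A^{n'}(\sigma^{-n'}y^{n,m})\,U(\sigma^{-n'}y^{n,m})\,H=\big(S(\sigma^{m'}y^{n,m})\,A^{m'}(y^{n,m})\big)^{-1}H.
\]

Choose $K$ with $\max\{K(A),2^\alpha\}<K<4^\alpha$, put $\theta=K4^{-\alpha}<1$, and suppose that $|n-m|\le3$. The points $y^{n,m}$ and $y^{n,m+1}$ agree on $(-\infty,m]$. Use the first expression together with \eqref{eq:telescope}, treating $U$ as one more factor. We find $\Phi_{n,m+1}(y)=g\,\Phi_{n,m}(y)$, where $g$ is a locally constant function of $y$ with
\[
\|g-I\|=O\Big(\sum_{l=0}^{n'}K^l2^{-\alpha(m+l)}\Big)=O(\theta^n).
\]
The second expression gives the same estimate for the passage from $\Phi_{n,m}$ to $\Phi_{n+1,m}$. Hence $\Phi_{n,n}$ converges to a map $\Phi=\widetilde\Phi H$ with $\widetilde\Phi\colon\Sigma\to\GL(d,\R)$ continuous, and $\Phi_{n+1,n-1}$ has the same limit. Since $(\sigma y)^{n+1,n-1}=\sigma(y^{n,n})$, we have
\[
\Phi_{n+1,n-1}(\sigma y)=A(y^{n,n})\,\Phi_{n,n}(y).
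\]
Letting $n\to\infty$ gives $\Phi(\sigma y)=A(y)\Phi(y)$.

By Lemma \ref{lem:furstenberg}, $H$ preserves a conformal structure or a finite union of proper subspaces. The map $\widetilde\Phi$ transports this object to a continuous $A$-invariant one. Strong irreducibility excludes the second possibility.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:threshold}(2)]
Let $\Sigma=\{-1,0,1\}^{\mathbb Z}$, $t=2^\alpha$, and $D(x)=\diag(t^{x_0},t^{-x_0})$. An \emph{excursion} of $x$ of size $n\ge1$ is an interval $[i,i+2n]$ such that $x_{i-1}\dots x_{i+2n}$ is one of the words
\[
0\,1^n(-1)^n\,0\quad(\text{sign }+),\qquad 0\,(-1)^n1^n\,0\quad(\text{sign }-).
\]
Distinct excursions are disjoint. Let $N_+=\left(\begin{smallmatrix}0&1\\0&0\end{smallmatrix}\right)$ and $N_-=N_+^T$, and fix a small $\delta>0$. If $0$ lies in an excursion $[i,i+2n]$ of sign $\pm$, put
\[
C(x)=I+\delta\,t^{-2|i+n|}N_\pm.
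\]
Otherwise put $C(x)=I$. Define $A(x)=C(\sigma x)D(x)C(x)^{-1}$.

If $x_0\ne0$, then $C(\sigma x)=D(x)C(x)D(x)^{-1}$, so $A(x)=D(x)$. If $x_0=0$, then $A(x)=C(\sigma x)C(x)^{-1}$. In this case $C(x)\ne I$ only if an excursion ends at $0$, and $C(\sigma x)\ne I$ only if an excursion begins at $1$. For an excursion of size $n$, such an event depends only on the coordinates in $[-2n-1,2n+1]$, and the resulting deviation from $I$ has norm $\delta2^{-2\alpha n}$. Therefore $A$ is $\alpha$-H\"older. For small $\delta$ we have $\|A\|\|A^{-1}\|\le t^2=4^\alpha$ everywhere.

As $C^{\pm1}$ are bounded, every ergodic measure has
\[
\lambda_1(\mu)=\Big|\int x_0\,d\mu\Big|\log t.
\]
This vanishes for the uniform Bernoulli measure. It is positive for any Bernoulli measure that gives different weights to $1$ and $-1$.

Finally, suppose that $\cL$ is a continuous invariant family of finite nonempty sets of lines. Let $y$ be a periodic point whose symbols have nonzero sum over a period. Its return map is hyperbolic, so $\cL(y)\subseteq\{[C(y)e_1],[C(y)e_2]\}$. Let $z$ be the point with $z_l=1$ for $l<0$ and $z_l=-1$ for $l\ge0$. It is a limit of periodic points with period words $0\,1^n(-1)^n\,0\,1$, at which $C=I+\delta N_+$. It is also a limit of periodic points with period words $0\,1^{n+1}(-1)^n$, at which $C=I$. Hence $\cL(z)=\{[e_1]\}$. Changing all signs gives $\cL(-z)=\{[e_2]\}$.

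Along the orbits of $\pm z$ the cocycle is diagonal. Both $\sigma^{-n}z$ and $\sigma^n(-z)$ converge to the constant sequence $1$. So at that fixed point $\cL$ equals both $\{[e_1]\}$ and $\{[e_2]\}$, which is absurd.
\end{proof}

\section{Generic Cocycles}\label{sec:generic}

We first show that a multiple exponent for any measure in $\cP$ leaves a trace at a periodic point. There are only countably many places to look for such a trace.

\begin{lemma}\label{lem:closing}
Let $\mu$ be ergodic with an Oseledets block of type $(a,e)$. For almost every $x$ there is a periodic point $p$, with $p_0=x_0$ and with a thin block of type $(a,e)$, such that the transitions $\tau_{\rm in}=([x,p],0)$ from $x$ to $p$ and $\tau_{\rm out}=([p,x],0)$ from $p$ to $x$ have invertible operators.
\end{lemma}

\begin{proof}
Fix $\eps>0$, small compared with $\kappa$ and with the gaps in the spectrum of $\mu$. Let $c$ satisfy \eqref{eq:tempered} for all exterior powers, and \eqref{eq:temperedline} for $\Lambda^aA$ and $\Lambda^{a+e}A$. By Poincar\'e recurrence, almost every $x$ has a sequence of times $n\to\infty$ along which $\sigma^nx\to x$, the values $c(\sigma^nx)$ are bounded, and the Oseledets splittings at $\sigma^nx$ converge to the one at $x$.

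Let $p$ be the periodic point that repeats $x_0\dots x_{n-1}$. Let $Z$ be the set of points that agree with $x$ on $[-m,n+m]$, where $m=m(n)\to\infty$ is chosen so that $p\in Z$. Then $Z$ also contains $\sigma^{ln}[x,p]$ and $\sigma^{-ln}[p,x]$ for all $l\ge0$. For $y\in Z$ and $0\le i\le n$,
\[
c(\sigma^ix)\le Ce^{\eps\min(i,n-i)},\qquad\dist(\sigma^iy,\sigma^ix)\le2^{-m-\min(i,n-i)}.
\]
So Lemma \ref{lem:product} applies to the orbit segments of $x$ and $y$ with weights $c(\sigma^ix)$, and the sum in its exponent is $O(2^{-\alpha m})$. With \eqref{eq:tempered} this gives $\|\Lambda^jA^n(p)\|\le Ce^{n(L_j(\mu)+\eps)}$. Hence for large $n$,
\begin{equation}\label{eq:upper}
L_j(p)\le L_j(\mu)+2\eps\qquad\text{for all }j.
\end{equation}

Now let $j\in\{a,a+e\}$ and $\cA=\Lambda^jA$, so that the top Oseledets space $F$ is a line. Put $\rho_n=\|\cA^n(x)|_F\|$. By the choice of $n$, the map $\rho_n^{-1}\cA^n(x)$ is within $o(1)$ of $\pm\pi_x$. By Lemma \ref{lem:product} and \eqref{eq:temperedline}, the same holds for $\rho_n^{-1}\cA^n(y)$, uniformly in $y\in Z$. For large $n$ these maps therefore preserve the cone
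\[
\mathcal C=\{v:\|v-\pi_xv\|\le\|\pi_xv\|\},
\]
and on it they multiply $\|\pi_xv\|$ by at least $1/2$. So nonzero vectors of $\mathcal C$ grow at rate at least $L_j(\mu)-\eps$ along the forward orbits of $p$ and of $[x,p]$. In particular $L_j(p)\ge L_j(\mu)-\eps$. Together with \eqref{eq:upper}, this gives
\[
\lambda_j(p)\ge\lambda_j(\mu)-3\eps,\qquad\lambda_{j+1}(p)\le\lambda_{j+1}(\mu)+3\eps\qquad(j=a,\ a+e),
\]
whenever the indices make sense. Thus \eqref{eq:thin} holds at $p$, with $\gamma$ bounded below independently of $\eps$.

For large $n$, continuity of $U_x$ puts the line $U_x([x,p])F(x)$ inside $\mathcal C$. If $S_p([x,p])$ killed this line, then by \eqref{eq:in} it would grow at rate at most $L_j(p)-\gamma<L_j(\mu)-\eps$, a contradiction. Hence $T^0_{\tau_{\rm in}}$ and $T^e_{\tau_{\rm in}}$ are nonzero, and $T_{\tau_{\rm in}}$ is invertible by Lemma \ref{lem:schur}. For $\tau_{\rm out}$, apply the same argument to the transposed maps along the backward orbit of $[p,x]$, using \eqref{eq:out}.
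\end{proof}

\begin{proposition}\label{prop:obstruction}
Suppose that some $\mu\in\cP$ has an exponent of multiplicity $e\ge2$. Then there are a periodic point $p$ with a thin block of type $(a,e)$ and probability measures $\nu',\nu''$ on $\PP E(p)$ with the following property. For every transition $\tau$ from $p$ to itself such that $T_\tau$ is invertible, $T_\tau\nu'=\nu''$.
\end{proposition}

\begin{proof}
Take $x$ and $\nu$ from Proposition \ref{prop:core}, with $x$ in the full measure set of Lemma \ref{lem:closing}, and take $p$ from that lemma. Put $\cA=\Lambda^{a+1}A$. Let $\tau=(b,n)$ have word $w$. For even multiples $N$ of the period, put $z_N=xp^{[N]}wp^{[N]}x$. Then $\tau_N=(z_N,2N+n)$ is a transition from $x$ to itself.

We have $U_x(z_N)=U_x([x,p])+O(e^{-\kappa N})$ and $\sigma^Nz_N\to b$. Since $T_{\tau_{\rm in}}$ is invertible, \eqref{eq:through} gives
\[
\cA^N(z_N)U_x(z_N)=\big(U_p(b)+o(1)\big)P^NT_{\tau_{\rm in}}.
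\]
In the same way,
\[
S_x(\sigma^{2N+n}z_N)\,\cA^N(\sigma^{N+n}z_N)=T_{\tau_{\rm out}}P^N\big(S_p(\sigma^nb)+o(1)\big).
\]
The $n$ factors in the middle converge to $\cA^n(b)$. Therefore
\[
T_{\tau_N}=T_{\tau_{\rm out}}P^N\big(T_\tau+o(1)\big)P^NT_{\tau_{\rm in}}.
\]
The left side preserves $\nu$. So $T_\tau+o(1)$ sends $\nu'_N=P^NT_{\tau_{\rm in}}\nu$ to $\nu_N''=(T_{\tau_{\rm out}}P^N)^{-1}\nu$. These measures do not depend on $\tau$. Let $(\nu',\nu'')$ be an accumulation point of $(\nu_N',\nu_N'')$.
\end{proof}

\begin{lemma}\label{lem:pairs}
If $\dim E\ge2$, the pairs $(g,h)$ with no common invariant probability measure on $\PP E$ form an open and dense subset of $\GL(E)^2$.
\end{lemma}

\begin{proof}
Openness follows from compactness of the space of probability measures. If $g$ and $h$ have a common invariant measure, Lemma \ref{lem:furstenberg} shows that for some $N\geq1$ the maps $g^N$ and $h^N$ act reducibly on $\Sym^2E$. So they fail to generate the algebra $\operatorname{End}(\Sym^2E)$. For each $N$, this failure is an algebraic condition on $(g,h)$. It does not hold when $g$ is diagonal with multiplicatively independent positive entries and all entries of $h$ are positive. A countable union of proper algebraic sets has dense complement.
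\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:generic}(1)]
Fix a periodic point $p$ and a type $(a,e)$ with $e\ge2$. Let $\mathcal O$ be the open set of cocycles that satisfy \eqref{eq:thin} at $p$. Fix three transitions $\tau_i=(b_i,n_i)$, $i=0,1,2$, from $p$ to itself, such that $n_i\ge1$ and the $b_i$ lie on distinct non-periodic orbits. Let $\mathcal G\subseteq\mathcal O$ consist of the cocycles for which the three maps $T_{\tau_i}$ are invertible and the pair
\[
(T_{\tau_0}^{-1}T_{\tau_1},\ T_{\tau_0}^{-1}T_{\tau_2})
\]
has no common invariant measure. The limits in Lemma \ref{lem:holonomy} converge locally uniformly in $A\in\mathcal O$. So $T_{\tau_i}$ depends continuously on $A$, and $\mathcal G$ is open.

We claim that $\mathcal G$ is dense in $\mathcal O$. Each $b_i$ is isolated in the union of the orbits of $p,b_0,b_1,b_2$. Hence a small perturbation can replace $A(b_i)$ by $A(b_i)g_i$, for any $g_i\in\SL(d,\R)$ near the identity, while changing nothing else on that union. This leaves $U^j_p(b_i)$ and $S^j_p(\sigma^{n_i}b_i)$ unchanged, and $T^j_{\tau_i}$ becomes
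\[
S^j_p(\sigma^{n_i}b_i)\;\Lambda^{a+j}\big(A^{n_i}(b_i)g_i\big)\;U^j_p(b_i).
\]
For $j=0$ and $j=e$ this is a scalar polynomial in $g_i$. It is not identically zero, because $\SL(d,\R)$ is transitive on Grassmannians. So after a first perturbation, all $T_{\tau_i}$ are invertible by Lemma \ref{lem:schur}.

Perturb again, now with $g_i$ fixing $\xi_0(b_i)$ pointwise and preserving $\xi_E(b_i)$. The map $U^1_p(b_i)$ identifies $E$ with $\xi_E(b_i)/\xi_0(b_i)$. So we can replace $T_{\tau_i}$ by $T_{\tau_i}h_i$ for arbitrary $h_i\in\SL(E)$ near the identity. Scalars act trivially on $\PP E$, so Lemma \ref{lem:pairs} proves the claim.

Thus $\mathcal O\setminus\mathcal G$ is nowhere dense. By Proposition \ref{prop:obstruction}, a cocycle with a multiple exponent for some $\mu\in\cP$ belongs to one of these countably many sets. This proves the first assertion.

Now fix $\mu$. Each function
\[
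A\mapsto L_j(\mu)=\inf_n\frac1n\int\log\|\Lambda^jA^n\|\,d\mu
\]
is upper semicontinuous on a Baire space, so it is continuous at a residual set of points. Hence a residual set of cocycles have simple spectrum and are continuity points of all the exponents. Each of them has a neighborhood on which the spectrum is simple.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:generic}(2)]
We use the coding of Sarig \cite{Sa} and Ben Ovadia \cite{BO}, in the form given in \cite[Thm.~3.1, Prop.~4.1]{BPV}. It provides a Markov shift $\Sigma$ on a countable alphabet, a H\"older map $\Pi\colon\Sigma\to M$ with $\Pi\sigma=f\Pi$, and an ergodic measure $\hat\mu$ with $\Pi_*\hat\mu=\mu$. The restriction of $\hat\mu$ to each cylinder $[i]$ is equivalent to the product of its marginals. Moreover, $\Pi$ is finite-to-one on the set $\Sigma^\#$ of sequences in which some symbol occurs infinitely often in the future and some symbol occurs infinitely often in the past.

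By the product structure, a word has positive measure as soon as each of its edges does. After deleting the null edges, $\hat\mu$ has full support. Then $\Sigma$ is transitive by ergodicity, and infinite because $\mu$ is non-atomic. For some $\alpha>0$, the map $A\mapsto A\circ\Pi$ is continuous from $C^r(M,\SL(d,\R))$ to the bounded $\alpha$-H\"older cocycles on $\Sigma$.

Finiteness of the alphabet was not used in Lemma \ref{lem:typical}, in Sections \ref{sec:hol} and \ref{sec:core}, or in Lemma \ref{lem:closing} and Proposition \ref{prop:obstruction}. The one exception is the H\"older continuity of the plane fields $\xi_W$ and $\zeta_W$, which is not needed in this section. So Proposition \ref{prop:obstruction} holds for $A\circ\Pi$ and $\hat\mu$, and there are still only countably many periodic points.

Repeat the proof of part (1), with $\mathcal O$ and $\mathcal G$ replaced by their preimages in $C^r(M,\SL(d,\R))$. A periodic point $p$ has infinitely many homoclinic orbits, and they lie in $\Sigma^\#$. We can therefore choose the $b_i$ so that the points $\Pi b_i$ lie on distinct non-periodic orbits of $f$. These orbits accumulate only on the orbit of $\Pi p$. Hence the required perturbations can be made with smooth bump functions centered at the $\Pi b_i$. The rest of the proof is unchanged.
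\end{proof}

\end{document}
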